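# The Colonel Blotto Game Is Complete for Exponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Borel's *Colonel Blotto* game, two players split their troops over weighted battlefields, and each collects the weight of the battlefields on which he outnumbers the other. The known general algorithms for this game take time polynomial either in the number of troops or in the inverse of the accuracy. Both quantities can be exponential in the length of the input. Behnezhad, Blum, Derakhshan, Hajiaghayi, Papadimitriou and Seddighin conjectured that maximizing the guaranteed expected weight is complete for exponential time.

We prove that computing this maximin value is EXP-complete when the troop counts and the weights are written in binary. The hardness holds for the original game, discrete or continuous, under every tie-breaking rule, and already for exponentially small error. It follows, with no complexity assumption, that the value cannot be computed in polynomial time.

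## 1 Introduction

The *Colonel Blotto* game goes back to Borel [8] and is a standard model of competition with limited resources. An instance consists of two troop counts and one weight for each battlefield. The players divide their troops simultaneously, and each battlefield goes to the larger force. The central question about the game is what expected weight a player can guarantee.

Explicit answers are known for special families. Gross and Wagner [12] solved the continuous game with two battlefields, Roberson [18] treated equal weights, and Hart [13] solved several discrete cases. Perchet, Rigollet and Le Gouic [16] handle the instances in which the solution of a relaxed game can be coupled so as to respect the budgets.

For general instances there are two kinds of algorithms. Ahmadinejad *et al.* [1] and Behnezhad *et al.* [4] solve the discrete game exactly, in time polynomial in the *number* of troops. Beaglehole *et al.* [2] reduce the dependence on the troops to polylogarithmic, at the price of an error $\epsilon$ and a running time polynomial in $1/\epsilon$. Bichler and Ghosh [6] recently gave a fully polynomial approximation scheme for the continuous game. None of these algorithms finds the value in time polynomial in the length of the input.

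Behnezhad *et al.* [3] conjectured that the game is complete for exponential time, both for the expected weight and for the probability of winning a majority. As evidence, they proved this for a generalization in which an arbitrary circuit computes the payoff, in the spirit of the EXP-completeness of succinct zero-sum games [10]. Later work established PPAD-hardness for variants that are not constant-sum or have more than two players [5, 7, 17]. All of these results change the game. In the original game a reduction can choose nothing but a list of weights and two numbers.

We prove the conjecture for the expected weight, which is the classical objective. We do not consider the majority objective. Our problem asks for the *value* of the game. The formulation in [3] asks for one probability of a maximin strategy, with the remark that the value would be the more natural output. For single probabilities we obtain hardness only under polynomial-space reductions (Corollary 8.3).

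## 2 Preliminaries

We write $[k]=\{1,\dots,k\}$ and $a^+=\max\{a,0\}$. For a nonnegative vector $\mathbf x$, we write $|\mathbf x|=\sum_i x_i$.

**The game.** An instance $\mathcal B(n,m,\mathbf w)$ has $k$ battlefields with positive weights $w_i$. Player 1 chooses $\mathbf x\ge 0$ with $|\mathbf x|\le n$, and player 2 chooses $\mathbf y\ge0$ with $|\mathbf y|\le m$. Allocations are integral in the *discrete* game and real in the *continuous* game. The game is constant-sum. Whatever the tie-breaking rule, the payoff of player 1 lies between
$$\mathsf u^-(\mathbf x,\mathbf y)=\sum_{i:\,x_i>y_i}w_i\qquad\text{and}\qquad \mathsf u^+(\mathbf x,\mathbf y)=\sum_{i:\,x_i\ge y_i}w_i .$$
A mixed strategy of player 1 *guarantees* $u$ if its expected payoff is at least $u$ against every $\mathbf y$. The *value* is the supremum of what he can guarantee. Numbers are written in binary unless we say otherwise.

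**Laws.** A *law* is a probability distribution of bounded support on $\mathbb R$. The unit mass at a point $a$ is $\langle a\rangle$. If $X$ has law $\nu$, then $\nu+s$ and $s-\nu$ are the laws of $X+s$ and $s-X$. The *distance* between two laws is the supremum of $|\int\theta\,d\nu-\int\theta\,d\nu'|$ over 1-Lipschitz functions $\theta$. It is at most $\mathbb E|X-X'|$ for every coupling.

**Error terms.** In the analysis of each reduction, $O(\cdot)$ hides a factor $2^{q(s)}$, where $q$ is a fixed polynomial and $s$ is the length of the system under discussion. The factor does not depend on the error parameter. A reduction can therefore make $O(\eta)$ smaller than a given positive rational by choosing an $\eta$ with polynomially many bits. Auxiliary symbols are local to each section.

## 3 Our Results & Techniques

One reduction covers both variants of the game and all tie-breaking rules.

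> **Theorem 3.1.** *For every language in EXP, there is a polynomial-time algorithm that maps each string to an integer $u$ and an instance $\mathcal B(n,m,\mathbf w)$ with integer data, such that the following hold.*
>
> *(a) If the string is in the language, player 1 has a distribution over integer allocations with $\mathbb E\,\mathsf u^-\ge u+1$ against every real allocation of player 2.*
>
> *(b) Otherwise, player 2 has a distribution over integer allocations with $\mathbb E\,\mathsf u^+\le u$ against every real allocation of player 1.*

> **Corollaries 8.1–8.3** (restated informally). *Computing the value of Colonel Blotto is EXP-complete. No algorithm approximates the value within $\epsilon$ in time polynomial in the input length and $\log(1/\epsilon)$. Unless EXP = PSPACE, highly accurate strategies cannot be sampled by polynomial-size circuits.*

**A ladder of scales.** Give one battlefield weight $1$ and the others tiny weights, and let player 2 have one more unit of troops than player 1. Player 1 then wins the heavy battlefield when he spends at least one unit less than his opponent on the light ones. Suppose there is a single light battlefield, of weight $\epsilon$, and player 1 wins ties. He does well by putting $0,1,2,\dots$ units on it with probabilities proportional to $\epsilon^{-1},\epsilon^{-2},\epsilon^{-3},\dots$. Each rung of this ladder pays, through the heavy battlefield, for the losses of the next rung. This is the shape of the two-battlefield solution of [12].

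We use many light battlefields, with weights $c_i\epsilon^{a_i}$. Call the allocations whose probability is proportional to $\epsilon^{-l}$ *level* $l$. Then the *bid on battlefield $i$* at level $l$ must stochastically dominate a lower part of the *total spending* at level $l-a_i$. Battlefields with the same exponent thus read copies of one distribution, which player 1 controls by correlating his bids at the lower level. At the top level, he must couple all these copies so that their sum fits his budget.

**Pinning.** For this coupling problem to be rigid, the distributions need atoms of prescribed mass. We add two battlefields with the same small exponent. They create exponentially many paths from the top level to the bottom. Moving an atom away from zero costs troops on every one of these paths, and player 1 cannot afford it.

**Computing with distributions.** With atoms available, the coupling problem can express equations of the form $\nu_a=\frac12(\nu_b+s)+\frac12(\nu_c+t)$. A law on an exponentially long interval stores an exponentially long table. Polynomially many such equations can move the entries of this table according to any circuit, so they can express an exponentially large linear program.

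All these steps make exponentially small errors. The textbook encoding of a computation as a linear program may double the error at each gate, and so it tolerates only doubly exponentially small errors. We therefore start from a more robust program based on low-degree polynomials.

### 3.1 Paper Outline

Section 4 proves the hardness of equations between distributions. Section 5 turns them into a coupling problem, and Section 6 embeds that problem in the continuous game. Section 7 passes to integer allocations and proves Theorem 3.1. Section 8 derives the corollaries.

## 4 Equations Between Distributions

Fix a language in EXP. We call its members *yes-instances* and the other strings *no-instances*.

### 4.1 A Linear System with a Gap

We identify bit strings with integers. A *succinct system* is a pair of circuits $\varphi,\psi:\{0,1\}^L\times\{0,1\}^L\to\{0,1\}^L$. A function $f:\{0,1\}^L\to[0,1]$ is a *$\xi$-solution* if the equations
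$$f(0)=0,\qquad f(1)=1,\qquad \mathbb E_j f(\varphi(i,j))=\mathbb E_j f(\psi(i,j))\quad\text{for all } i$$
hold within $\xi$, where $j$ is uniform.

**Lemma 4.1.** *In polynomial time one can compute a succinct system and a rational $\xi>0$ such that yes-instances have a $0$-solution and no-instances have no $\xi$-solution.*

The proof recasts known ideas as a linear program: arithmetization [14, 11], and the comparison of low-degree polynomials at random points that underlies the refereed games of Feige and Kilian [9].

*Proof.* The usual tableau construction gives a layered NAND circuit with $2^r$ gates per layer and at most $2^r$ layers, where $r$ is polynomial. Gate $g\in\{0,1\}^r$ of layer $0$ has value $g_1$. The two predecessors of any later gate can be computed in polynomial time from the input string. Gate $0$ of the last layer has value $1$ exactly on yes-instances.

Let $\mathbb F$ be a field of characteristic 2, and let $V_s$ be the multilinear extension of the values of layer $s$. Thus $V_0(z)=z_1$. By the Cook–Levin construction, we can compute from $s$ a 3CNF $\chi_s(g,a,b,y)$ with the following property. For each $g$ it has exactly one satisfying $(a,b,y)$, and there $a,b$ are the predecessors of gate $g$ of layer $s+1$. Viewing $\chi_s$ as a product of cubic polynomials, we have
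$$V_{s+1}(z)=\sum_{g,a,b,y\text{ Boolean}}\ \prod_{i=1}^r\big(z_ig_i+(1-z_i)(1-g_i)\big)\cdot\chi_s(g,a,b,y)\cdot\big(1-V_s(a)V_s(b)\big).$$

List $V_s$, then the summand, then its partial sums one variable at a time until $V_{s+1}$ is reached. Doing this for every layer gives polynomials $P_0,\dots,P_T$, which we pad to the same polynomial number of variables. Their degrees are at most a polynomial $d$, and $T$ is at most exponential. Moreover,
$$P_{t+1}(z)=\Phi_t\big(z,P_t(\alpha_t(z)),P_t(\beta_t(z))\big),$$
where $\Phi,\alpha,\beta$ are computable in polynomial time, and $P_T(0)$ is the output of the circuit. Neither $d$ nor $T$ depends on $\mathbb F$. We choose $|\mathbb F|\ge 8dT$ with $\log|\mathbb F|$ polynomial, using an irreducible polynomial $X^{2\cdot3^j}+X^{3^j}+1$.

Introduce unknowns $A(t,z,v)$ and $B(t,z,h)$ in $[0,1]$, where $v\in\mathbb F$ and $h$ is a univariate polynomial of degree at most $d$. For all $t<T$, all $z$, and all $\tau,v\in\mathbb F$, impose
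$$\sum_hB(t,z,h)=1,\qquad \sum_{h:\,h(\tau)=v}B(t,z,h)=A\big(t,(1-\tau)\alpha_t(z)+\tau\beta_t(z),v\big),$$
$$\sum_{h:\,\Phi_t(z,h(0),h(1))=v}B(t,z,h)=A(t+1,z,v),\qquad A(0,z,P_0(z))=1,\qquad A(T,0,0)=0.$$
On a yes-instance, the indicators of the true values and of the true restrictions to lines satisfy these equations.

Suppose now that they all hold within $\xi'=1/(12T)$, and let $e_t=\max_z\big(1-A(t,z,P_t(z))\big)$. Fix $t$ and $z$, and let $h^*(\tau)=P_t((1-\tau)\alpha_t(z)+\tau\beta_t(z))$. Average the second equation over $\tau$ with $v=h^*(\tau)$. Every $h\ne h^*$ agrees with $h^*$ in at most $d$ points, so
$$1-e_t-\xi'\le B(t,z,h^*)+2d/|\mathbb F|.$$
The third equation then gives $e_{t+1}\le e_t+2\xi'+2d/|\mathbb F|$. Since $e_0\le\xi'$, we get $e_T\le1/2$. On a no-instance, however, the last equation gives $e_T\ge1-\xi'$, a contradiction.

Finally, name the equations and the unknowns by $L$-bit strings, keeping the names $0$ and $1$ for the two constants. Let $\varphi(i,j)=j$ if unknown $j$ occurs on the left of equation $i$, and let $\psi(i,0)$ name its right side. Set all other values of $\varphi$ and $\psi$ to $0$. A $\xi$-solution satisfies every equation within $3\cdot2^L\xi$, so $\xi=\xi'/(3\cdot 2^L)$ works. ∎

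### 4.2 Removing the Circuits

**Definition 4.2.** An *averaging system* consists of a positive integer $N$, unknown laws $\nu_v$ with rational *nominal means* $m_v\in[-N,N]$, and an explicit list of equations of the forms
$$\nu_a=\langle0\rangle\qquad\text{and}\qquad\nu_a=\tfrac12(\nu_b+s)+\tfrac12(\nu_c+t).$$
Here $s,t$ are integers in $[-N,N]$, and the right side of the second form is a mixture. The nominal means must satisfy the equations obtained by taking expectations. An *exact solution* consists of laws on the integers of $[-N,N]$ that have the nominal means and satisfy the equations. A *$\xi$-solution* consists of arbitrary laws for which the two sides of each equation are within distance $\xi$.

**Lemma 4.3.** *In polynomial time one can compute an averaging system and a rational $\xi\in(0,1)$ such that yes-instances have an exact solution and no-instances have no $\xi$-solution.*

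*Proof.* We start from Lemma 4.1 and work on a cube $\{0,1\}^D$. Its bits hold $i$, $j$, the gates of both circuits, and an $L$-bit output register.

**Step 1: Local operations.** A *local step* chooses by a fair coin one of two given Boolean functions of two given bits, and writes the result into a given bit. For a sequence $\mathcal P$ of local steps and $F:\{0,1\}^D\to[0,1]$, let $\mathcal PF(y)$ be the expected value of $F$ after running $\mathcal P$ from $y$.

Let $\mathcal P_\varphi$ randomize $j$, compute $\varphi(i,j)$ into the output register, and clear all other bits. Define $\mathcal P_\psi$ in the same way. Let $\mathcal P_0$ and $\mathcal P_1$ write the constants $0$ and $1$ into the output register and clear the other bits. If $f$ is the restriction of $F$ to the cleared points, the succinct system says exactly that
$$\mathcal P_\varphi F=\mathcal P_\psi F,\qquad \mathcal P_0F=0,\qquad \mathcal P_1F=1. \tag{1}$$

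Introduce an unknown function for each suffix of these four programs. Split two consecutive functions along the at most three bits involved in the step between them. On each piece, both outcomes of the step are translations onto pieces. Hence (1) is expressed by constant functions and polynomially many relations of two kinds, between $[0,1]$-valued functions on subcubes:

1. $F'$ and $F''$ are the restrictions of $F$ to the two halves of its subcube.
2. $F(y)=\frac12F'(y-s)+\frac12F''(y-t)$, where translation by $s$ and by $t$ maps the subcubes of $F'$ and $F''$ onto that of $F$.

**Step 2: Functions as laws.** For $F$ on a subcube $C$, let $\mathrm{enc}(F)$ be the law of $4y+b$. Here $y$ is uniform in $C$. Given $y$, the digit $b$ is uniform in $\{1,2\}$ with probability $F(y)$, and uniform in $\{0,3\}$ otherwise. The mean of $\mathrm{enc}(F)$ depends only on $C$. The two relations become
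$$\nu=\tfrac12\nu'+\tfrac12\nu''\qquad\text{and}\qquad\nu=\tfrac12(\nu'+4s)+\tfrac12(\nu''+4t).$$
The encoding of each of the constants $0,\frac12,1$ on a subcube is obtained from $\langle 0\rangle$ by at most $D+2$ averaging equations, one digit at a time. For each unknown function on $C$, with law $\nu$, we also add an unknown $\bar\nu$ and the *guard*
$$\mathrm{enc}(\tfrac12\text{ on }C)=\tfrac12\nu+\tfrac12\bar\nu .$$
Its intended solution is $\bar\nu=\mathrm{enc}(1-F)$. The nominal means are determined by the subcubes and satisfy the required equations. Taking $N=2^{D+2}$, a yes-instance has an exact solution.

**Step 3: Decoding.** Consider a $\xi$-solution. For an integer $y$, let $\theta_y$ be the 1-Lipschitz function that is $1$ on $[4y+1,4y+2]$ and $0$ outside $(4y,4y+3)$. Decode an unknown $\nu$ attached to $C$ as $F_\nu(y)=|C|\int\theta_y\,d\nu\ge0$.

By the guard, $F_\nu\le1+O(\xi)$ on $C$ and $F_\nu=O(\xi)$ outside $C$. The first kind of equation gives $F_\nu=F_{\nu'}+F_{\nu''}+O(\xi)$, so relation 1 holds within $O(\xi)$. The second kind gives relation 2 within $O(\xi)$. After truncating the values at $1$, (1) therefore holds within $O(\xi)$. For small enough $\xi$, Lemma 4.1 rules this out on no-instances. ∎

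## 5 Mixing Systems

We now define the coupling problem that player 1 will face. It is a form of joint mixability, whose relevance to Blotto games was shown in [16]. Here the marginals are unknown and some of them are shared.

**Definition 5.1.** A *mixing system* consists of sources and patterns.

A *source* $s$ has a rational *width* $\ell_s\in(0,1]$, a rational *rate* $p_s\in(0,1)$, and $r_s\ge1$ *outlets*. We require $\ell_s=1$ if $r_s>1$. Once a law $\nu_s$ on $[0,4\ell_s]$ is chosen, outlet $e\in[r_s]$ is a random variable that is

- *off*, with value $0$, with probability $(1-p_s)^e$;
- *on*, with a value drawn from $\nu_s$, with probability $p_s(1-p_s)^{e-1}$;
- *on*, with value $4$, with probability $1-(1-p_s)^{e-1}$.

A *pattern* $\pi$ has a rational probability $q_\pi\in(0,1)$, an integer *target* $b_\pi\ge0$, and integer *counts* $0\le k_\pi(s)\le r_s$, of which at most three are nonzero. The probabilities sum to $1$. One pattern is *idle*: its counts and its target are zero. The numbers $r_s$ and $b_\pi$ are written in unary.

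Let $V$ be the total value of all outlets. The system must be *balanced*:

- **(B1)** For each $s$, the expected number of its outlets that are on equals $\sum_\pi q_\pi k_\pi(s)$.
- **(B2)** If each $\nu_s$ has mean $2\ell_s$, then $\mathbb EV=\sum_\pi q_\pi b_\pi$.

**Definition 5.2.** A *coupling* consists of laws $\nu_s$ and a joint distribution of the outlets and a random pattern $\Pi$ with $\Pr[\Pi=\pi]=q_\pi$. An outcome is *correct* if exactly $k_\Pi(s)$ outlets of each source $s$ are on.

A coupling is *perfect* if it is always correct, always has $V=b_\Pi$, and each $\nu_s$ is the law of a sum of four, possibly dependent, uniform variables on $[0,\ell_s]$. It is an *$\eta$-coupling* if it is correct with probability at least $1-\eta$, it has $\mathbb E(V-b_\Pi)^+\le\eta$, and each $\nu_s$ has mean at least $2\ell_s-\eta$.

The next fact is a special case of a theorem of Mao, Wang and Wang [15]. We include a short proof.

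**Observation 5.3.** *A law with mean $2$ and finite support in an interval of length $2$ is the law of a sum of four uniform variables on $[0,1]$.*

*Proof.* Center all variables. The law is a mixture of mean-zero laws on at most two points, and the point mass at $0$ is given by two opposite pairs. So suppose the support is $\{b-g,b\}$ with $0<b<g\le2$. Let $X$ be uniform on $[-g/2,g/2)$, and let $X'$ be $b-X$ reduced modulo $g$ into the same interval. Then $X'$ is uniform, and $X+X'$ has mean $0$ and values in $\{b-g,b\}$.

It remains to write each of $X$ and $X'$ as a sum of two uniform variables on $[-\frac12,\frac12]$. Choose vectors $e,e'\in\mathbb R^3$ of length $\frac12$ whose sum has length $g/2$. Take their inner products with a uniform point of the unit sphere. Projections of that point are uniform, by Archimedes' theorem. ∎

**Lemma 5.4.** *In polynomial time one can compute a mixing system and a rational $\eta>0$ such that yes-instances have a perfect coupling and no-instances have no $\eta$-coupling.*

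*Proof.* Take the averaging system and $\xi$ from Lemma 4.3.

**Step 1: Reflected equations.** We rewrite the system as equations $e=1,\dots,M$ of the form
$$\frac1{|L_e|}\sum_{a\in L_e}\nu_a=\frac1{|R_e|}\sum_{c\in R_e}(s_e-\nu_c), \tag{2}$$
where $L_e$ and $R_e$ are disjoint and have the same size, $1$ or $2$. For $\nu_a=\langle0\rangle$ we use $s_e=0$ and $R_e=\{\bot\}$, where $\nu_\bot=\langle0\rangle$ is fixed and $m_\bot=0$. We replace $\nu_a=\frac12(\nu_b+s)+\frac12(\nu_c+t)$ by
$$\nu_{a'}=0-\nu_a,\qquad \nu_{a''}=0-\nu_{a'},\qquad\nu_{b'}=-s-\nu_b,\qquad\nu_{c'}=-t-\nu_c,$$
together with the equation that has $L_e=\{a,a''\}$, $R_e=\{b',c'\}$ and $s_e=0$. The four new unknowns get the implied nominal means.

An exact solution extends to one on $[-2N,2N]$ in which the laws on the left of each equation coincide. Conversely, laws that satisfy (2) within $\xi/3$ give a $\xi$-solution. Let $\mathcal U$ be the set of unknowns, not including $\bot$.

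**Step 2: The system.** Set
$$h=\frac1{10N},\qquad \rho=\frac{h\xi}{100},\qquad p=\frac{\rho}{2M(8+|\mathcal U|)},\qquad p_e=p(1-p)^{e-1}.$$
Each $v\in\mathcal U$ becomes a source of width $1$ and rate $p$ with $M$ outlets. We say that $v$ *takes part at stage $e$* in a pattern if its count there is $M-e+1$. Its *signal* $Y_v$ is then the total value of its outlets minus $4(M-e)$. We put $Y_\bot=2$. Every other source is private to the patterns that introduce it and has one outlet.

For each $e$ and each $(a,c)\in L_e\times R_e$, let
$$\alpha=1-h(s_e-m_a-m_c)\in[\tfrac12,\tfrac32],\qquad \ell=\frac{\alpha+2\rho}4,\qquad\beta=2(\ell-\rho)\in(0,1),\qquad q=\frac{p_e}{|L_e|}.$$
Add a source $C$ of width $\ell$ and rate $q\ell/\rho$, and a source $C'$ of width $(1-\beta)/2$ and rate $q(\ell/\rho-1)$. We use the same letters for their values. Add two patterns:

- A *main* pattern of probability $q$, in which $C$ is on and $a,c$ take part at stage $e$. Its target is the integer for which $V=b_\pi$ means $Y_a+Y_c+C=5$. If $c=\bot$, it has no outlets.
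- A *rest* pattern of probability $q(\ell/\rho-1)$, in which $C$ and $C'$ are on. Its target is $1$.

For each $v\in\mathcal U$ that does not occur in equation $e$, add a source $C''$ of width $1$ and rate $p_e$. Also add a *spare* pattern of probability $p_e$, in which $C''$ is on and $v$ takes part at stage $e$. Its target means $Y_v+C''=4$.

These probabilities sum to at most $\frac12$, and the idle pattern takes the remainder.

Each $v$ takes part at stage $e$ with total probability $p_e$, and its outlet $j$ is on with probability $p_1+\dots+p_j$. This gives (B1). The *intended use* of outlet $j$ is to have value $4$ at the stages before $j$, to equal the signal at stage $j$, and to be off otherwise.

To check (B2), use the outlets in this way with all signals equal to $2$. Set $C=\alpha$ in main patterns and $C=\beta$ in rest patterns, and set $C'=1-\beta$ and $C''=2$. Each source then has mean twice its width. Rest and spare patterns meet their targets. The main patterns of stage $e$ meet theirs on average, because the nominal means satisfy (2) and so $\alpha$ averages to $1$.

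**Step 3: Yes-instances.** Use the outlets as intended, with $Y_v=2+h(X_v-m_v)$. In a main pattern, draw $X_c$ from the exact solution and put $X_a=s_e-X_c$ and $C=\alpha$. In a spare pattern, draw $X_v$ from the exact solution and put $C''=4-Y_v$. In a rest pattern, put $C=\beta$ and $C'=1-\beta$. Every target is met. Since the laws on the left of (2) coincide, each $X_v$ has the same law at all stages.

Observation 5.3 applies to the laws of $Y_v$ and $C''$. Two mirror-image pairs of uniform variables give $C'$. For $C$, take two mirror-image pairs in $[\ell-\rho,\ell]$ with probability $\rho/\ell$, and in $[0,\ell-\rho]$ otherwise. The resulting sums are $\alpha$ and $\beta$. The coupling is perfect.

**Step 4: No-instances.** Consider an $\eta$-coupling. By (B2) and the lower bounds on the means, $\mathbb E(V-b_\Pi)\ge-O(\eta)$. Hence $\mathbb E|V-b_\Pi|=O(\eta)$, and each $\nu_s$ has mean $2\ell_s+O(\eta)$.

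In its rest pattern, $C'$ has mean $1-\beta+O(\eta)$, so $C$ has mean $\beta+O(\eta)$ there. The overall mean of $C$ then forces it to have mean $\alpha+O(\eta)$ in its main pattern. Since $C\le4\ell=\alpha+2\rho$,
$$\mathbb E\big[\,|C-\alpha|\ \big|\ \text{the main pattern of }C\,\big]\le4\rho+O(\eta). \tag{3}$$

Next, outside an event of probability $O(\eta)$, outlet $j$ of $v$ is on exactly when $v$ takes part at a stage $e\le j$. This follows by induction on the stage. At stage $e$, outlets $1,\dots,e-1$ have used up their probability of being on, so the count forces all the others to be on. This uses up outlet $e$.

For $e\le j$, let $d(j,e)\ge0$ be the expectation of $4$ minus the value of outlet $j$ of $v$, restricted to the event that $v$ takes part at stage $e$, and summed over $v$. The means of the laws give the first identity below. Summing the targets of the main and spare patterns of stage $e$ gives the second:
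$$\sum_{e\le j}d(j,e)=2p_j|\mathcal U|+O(\eta),\qquad\sum_{j\ge e}d(j,e)=2p_e|\mathcal U|+O(\eta).$$
Multiply these by $j$ and by $e$ respectively, sum, and subtract. We get $\sum_{e\le j}(j-e)\,d(j,e)=O(\eta)$.

So at the stages before $j$, outlet $j$ differs from $4$ by $O(\eta)$ on average. Those stages have probability $p_1+\dots+p_{j-1}$, which is exactly the mass of the additional atom at $4$ in Definition 5.1. Subtracting this atom shows that, at stage $j$, the law of the outlet is within distance $O(\eta)$ of the law of source $v$. The same holds for the signal $Y_v$.

Now map the law of each source $v$ by $Y\mapsto m_v+(Y-2)/h$. Condition on the main patterns of stage $e$. By (3), they couple the two sides of (2) up to distance $4\rho/h+O(\eta)$. For small enough $\eta$ this is below $\xi/3$, which is impossible on a no-instance. ∎

## 6 Continuous Colonel Blotto

The goal of this section is the following theorem.

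**Theorem 6.1.** *Given a mixing system and a rational $\eta>0$, one can compute in polynomial time rational weights $\mathbf w$, a positive integer $n_0$, and rationals $\delta>0$ and $u_0<u_1$, such that the following hold in the continuous game.*

*(a) If there is a perfect coupling, player 1 can guarantee $u_1$ in $\mathcal B(n_0,n_0+1,\mathbf w)$ with payoff $\mathsf u^+$.*

*(b) If a finitely supported strategy guarantees $u_0$ in $\mathcal B(n_0+\delta,n_0+\delta+1,\mathbf w)$ with payoff $\mathsf u^-$, then there is an $\eta$-coupling.*

### 6.1 The Instance

**Parameters.** We use two small numbers. The first is $\delta=2^{-T}$. In this section $O(\cdot)$ may also hide a polynomial in $T$. We take $T$ polynomially large, so that $\delta$ is below all rates and pattern probabilities and the final $O(\delta)$ errors are below $\eta$.

The second number, $\epsilon$, is chosen last. A quantity is *negligible* if it is at most $\epsilon\cdot2^{\mathrm{poly}}$, where the polynomial is in $T$ and the length of the mixing system. An $\epsilon$ with polynomially many bits makes the negligible quantities below as small as we need.

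**Groups.** We create one *group* for each source and one for each pattern. A group $g$ has a rate $p_g$, a number $r_g$ of *readers*, an integer *jump* $\tau_g$, and a list of widths.

- The group of a source $s$ has rate $p_s$, has $r_s$ readers, and has four widths equal to $\ell_s$.
- The group of a pattern $\pi$ has rate $q_\pi$ and one reader. Its list is empty unless $\pi$ is idle.
- For each $t\in[T]$, the list of the idle group has $T-t+2$ *calibration pairs*. Each such pair consists of two widths $2^{-t}$. Note that $\sum_{t=1}^T(T-t+2)2^{-t}=T$.

The jumps use the standard power-sum construction of sets with distinct sums. Number the sources $s=1,2,\dots$, and let $Q$ be one more than the number of outlets times $\max_s s^6$. Define *tags*
$$t_s=\sum_{d=0}^6s^dQ^d,\qquad t_*=1+2\sum_sr_st_s,\qquad t_\pi=t_*-\sum_sk_\pi(s)t_s .$$
Each reader carries the tag of its group. Let $b'_\pi=b_\pi$, except that $b'_\pi=T$ for the idle pattern. With $K=1+\max_\pi b'_\pi$, set
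$$\tau_s=Kt_s,\qquad\tau_\pi=Kt_\pi+K-1-b'_\pi,\qquad\sigma=Kt_*+K-1 .$$
All these integers have polynomial magnitude.

**Observation 6.2.** *A set of readers has total tag $t_*$ if and only if it consists of the reader of one pattern $\pi$ and $k_\pi(s)$ readers of each source $s$.*

*Proof.* Sufficiency is clear. For necessity, note that each $t_\pi$ exceeds $t_*/2$, while the tags of all source readers sum to less than $t_*/2$. So the set contains exactly one pattern reader, say that of $\pi$. If it contains $k(s)$ readers of $s$, comparing digits in base $Q$ gives $\sum_sk(s)s^d=\sum_sk_\pi(s)s^d$ for $d\le6$.

Let $P$ be a polynomial of degree at most $3$ whose roots are exactly the support of $k_\pi$. Then $\sum_sk(s)P(s)^2=0$, so $k$ vanishes outside that support. The invertibility of Vandermonde matrices gives $k=k_\pi$. ∎

**Battlefields.** Number the groups $g=1,2,\dots$, and let $H$ be one more than twice their number. Put
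$$L=\big\lceil\log_2\big(4(\sigma+1)/\delta^4\big)\big\rceil,\qquad A=40HL,\qquad J=8LA+H .$$
There is one *heavy* battlefield, of weight $1$. Each *light* battlefield $i$ has weight $w_i=c_i\epsilon^{a_i}$, as follows.

| Light battlefields | How many | Exponent $a_i$ | Coefficient $c_i$ |
|---|---|---|---|
| readers of $g$ | one for each $e\in[r_g]$ | $4LA+g$ | $(1-p_g)^{-(e-1)}$ |
| jump fields of $g$ | $\tau_g$ | $4LA+H-g$ | $1$ |
| fine fields of $g$ | one for each width $\ell_i$ in the list | $4LA+H-g$ | $\delta\ell_i/p_g$ |
| base pin of $g$ | one | $3LA+g$ | $1-p_g$ |
| reader pin of $g$ | one | $3LA+H-g$ | $1$ |
| doublers | two | $A$ | $1$ |
| dummies | one for each battlefield above | $A-2H$ | $1$ |

The jump fields and fine fields of $g$ are its *base fields*. Their common exponent $l_g=4LA+H-g$ is its *base level*. The total light weight $W$ is negligible, and in particular $W\le1$.

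**Words.** A *word* is a finite sequence of light battlefields, possibly empty and possibly with repetitions. Its exponent is the sum of the exponents of its letters, and its coefficient is the product of their coefficients. Let $R(l)$ be the number of words of exponent less than $l$. Thus $R(l)=0$ for $l\le0$, and
$$R(l)=1+\sum_iR(l-a_i)\qquad\text{for }l\ge1. \tag{4}$$
This recurrence computes $R(1),\dots,R(J)$ in polynomial time.

**Claim 6.3.** *Up to the order of their letters, the words of exponent $J$ are the following, for each group $g$:*

1. *a reader and a base field;*
2. *a base field, the base pin, and $L$ doublers;*
3. *a reader, the reader pin, and $L$ doublers;*
4. *both pins and $2L$ doublers.*

*Proof.* Such a word has at most $9L$ letters, and at most two of them belong to groups. Let $r<2H$ be the sum of the residues modulo $A$ of the letters that belong to groups, and let $t$ be the number of dummies. Then $r-2Ht\equiv H\pmod A$. The two sides differ by less than $A$, so $t=0$ and $r=H$. Hence there are exactly two letters from groups, with residues $g$ and $H-g$. They determine the number of doublers. ∎

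Call a level $l\in[J]$ *active* if both $l$ and $J-l$ are exponents of words. For an active $l$, let $d(l)$ be the largest coefficient of a word of exponent $J-l$. In particular $d(J)=1$. Define
$$\kappa_i=\begin{cases}1-p_g&\text{if $i$ is a base field of $g$,}\\ 0&\text{if $i$ is a dummy,}\\ d(a_i)&\text{otherwise.}\end{cases}$$

**Observation 6.4.**

*(i) If $l$ is active, then $R(l+1)\le2R(l)$.*

*(ii) A word of exponent $J-l_g$ either is a single reader of $g$, or consists of the base pin of $g$ and $L$ doublers. In the second case its coefficient is $1-p_g$. Hence $d(l_g)$ is the largest coefficient of a reader of $g$.*

*(iii) For each $i$ that is not a dummy, some word has exponent $J-a_i$, coefficient $\kappa_i$, and at least $L-1$ doublers.*

*Proof.* By Claim 6.3, a word with an active exponent $l$ contains no dummy. Replacing its first letter by the dummy of that letter is an injection into the words of exponent less than $l$. This proves (i). Parts (ii) and (iii) are read off from Claim 6.3. When $i$ is a reader, we use that base fields have coefficients at most $1$, so the word with the reader pin attains the maximum. ∎

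We complete the instance by setting
$$\Gamma=\delta+\sum_ic_i\kappa_i\ge1,\qquad n_0=R(J)-1+\sigma,$$
$$u_0=W-(\Gamma+\delta^2)\epsilon^J,\qquad u_1=W-(\Gamma+\delta^2/2)\epsilon^J .$$

We may assume that both players put their unused troops on the heavy battlefield. For the rest of this section, $\mathbf x$ and $\mathbf y$ denote only the light parts of the allocations. When the budget of player 2 is larger by $1$, we have
$$\mathsf u^+=W+\mathbf 1\big[|\mathbf x|+1\le|\mathbf y|\big]-\sum_iw_i\mathbf 1[x_i<y_i],\qquad \mathsf u^-=W+\mathbf 1\big[|\mathbf x|+1<|\mathbf y|\big]-\sum_iw_i\mathbf 1[x_i\le y_i]. \tag{5}$$

### 6.2 From a Coupling to a Strategy

Fix a perfect coupling. For $l\in[J]$, let $\mathbf x^l$ be the allocation with $x^l_i=R(l-a_i)$. By (4), $|\mathbf x^l|+1=R(l)$. We define a measure $\mu_l$ on allocations $\mathbf x\ge\mathbf x^l$. It is zero if $l$ is not active. Otherwise it has mass $d(l)$ and is given as follows.

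**Base levels.** At $l=l_g$, only the base fields of $g$ differ from $\mathbf x^l$, where they are $0$. There are three parts.

- With mass $1-p_g$, all base fields are $0$.
- With mass $p_g$, the jump fields are $1$ and each fine field $j$ is uniform on $[0,\ell_j]$. For a source $s$, the four fine fields are coupled so that their sum has law $\nu_s$. For the idle group, each calibration pair is coupled to have constant sum, so the fine fields add up to $T$.
- With mass $d(l)-1$, all base fields are $1$. This part exists only if $r_g>1$.

**The top level.** At $l=J$, draw an outcome of the coupling and start from $\mathbf x^J$. For each outlet $e$ of a source $s$ that is on, add $\tau_s$ plus its value to reader $e$ of $s$. Add $\tau_\Pi$ to the reader of $\Pi$, and add $T$ more if $\Pi$ is idle. The total amount added is exactly $\sigma$.

**Other active levels.** Here $\mu_l=d(l)\langle\mathbf x^l\rangle$.

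All these allocations satisfy $|\mathbf x|\le n_0$. For a base level $l$, this holds because the number of base fields is at most $R(l+1)-R(l)$.

**Lemma 6.5.** *Let $0\le l<J$ and $R(l)\le|\mathbf y|<R(l+1)$. With $\mu_{l'}=0$ for $l'>J$, we have*
$$\sum_ic_i\,\mu_{l+a_i}(x_i<y_i)\le\begin{cases}\Gamma&\text{if }l=0,\\ \mu_l\big(|\mathbf x|+1\le|\mathbf y|\big)&\text{if }l\ge1.\end{cases}$$

*Proof.* If $l=0$, then $|\mathbf y|<1$. A fine field contributes at most $c_i(1-p_g+p_gy_i/\ell_i)=c_i\kappa_i+\delta y_i$. Every other battlefield contributes at most $c_i\kappa_i$. The sum is at most $\Gamma$.

Let $l\ge1$, and suppose the term of some $i$ is nonzero. Then $l+a_i$ is active. Also $l$ is the exponent of a word, since $R(l)<R(l+1)$. Hence $l$ is active. A nonzero term requires $y_i>R(l)$, so by Observation 6.4(i) there is only one such term.

If $l$ is not a base level, the right side is $d(l)\ge c_id(l+a_i)$, which suffices. Suppose $l=l_g$. If $i$ is not a reader of $g$, then $c_id(l+a_i)=1-p_g$ by Observation 6.4(ii), and $\mu_l$ has this much mass at $\mathbf x^l$.

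Finally, if $i$ is a reader of $g$, then $l+a_i=J$. Let $\nu$ be the law of the sum of the fine fields in the middle part of $\mu_l$. By Definition 5.1, $c_i$ times the law of $x_i-R(l)$ under $\mu_J$ equals
$$(1-p_g)\langle0\rangle+p_g(\nu+\tau_g)+(c_i-1)\langle\tau_g+4\rangle .$$
This is a submeasure of the distribution of $|\mathbf x|+1-R(l)$ under $\mu_l$. Since $y_i\le|\mathbf y|$, the inequality follows. ∎

*Proof of Theorem 6.1(a).* Define $\zeta\in(0,1)$ by $\Gamma/(1-\zeta)=\Gamma+\delta^2/2$, and let $C=2\sum_ic_i$. Put
$$\mu=\sum_{l=1}^J\epsilon^{-l}\Big((1-\zeta)\mu_l+\zeta C^{-l}\langle\mathbf x^l\rangle\Big).$$
We claim that for every $\mathbf y\ge0$,
$$\sum_iw_i\,\mu(x_i<y_i)\le\Gamma+\mu\big(|\mathbf x|+1\le|\mathbf y|\big). \tag{6}$$
Let $l\in\{0,\dots,J\}$ be largest with $R(l)\le|\mathbf y|$, and multiply (6) by $\epsilon^l$. Split the left side according to the battlefield $i$ and the level $l'$.

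- Terms with $l'-a_i>l$ vanish, because there $x_i\ge R(l+1)>|\mathbf y|$.
- Terms with $l'-a_i<l$ have a negligible sum.
- Terms with $l'-a_i=l$ occur only if $l<J$. Their $(1-\zeta)$ parts are covered by Lemma 6.5. Their $\zeta$ parts sum to at most $\zeta\sum_ic_iC^{-l-1}=\zeta C^{-l}/2$.

The right side has at least $\zeta C^{-l}$ that we have not yet used. This comes from the atom at $\mathbf x^l$ if $l\ge1$, and from $\zeta\Gamma$ if $l=0$. So (6) holds for small enough $\epsilon$.

The mass of $\mu$ is at least $(1-\zeta)\epsilon^{-J}$. By (5) and (6), the normalization of $\mu$ guarantees $W-\Gamma\epsilon^J/(1-\zeta)=u_1$. ∎

### 6.3 From a Strategy to a Coupling

Fix a strategy as in Theorem 6.1(b), and scale it to a measure $\mu$ of mass $\epsilon^{-J}$. Let $\Gamma'=\Gamma+\delta^2$. By (5),
$$\sum_iw_i\,\mu(x_i\le y_i)\le\Gamma'+\mu\big(|\mathbf x|+1<|\mathbf y|\big)\qquad\text{for all }\mathbf y\ge0. \tag{7}$$
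If $\mathbf y$ exceeds the budget of player 2, this holds simply because $W\le1$.

List the allocations by increasing total. That is, write $\mu$ as the image of Lebesgue measure under a step function $\mathbf x(\cdot)$ on $(0,\epsilon^{-J}]$ with $|\mathbf x(\cdot)|$ nondecreasing. For $l\in[J]$ and $u\in(0,\epsilon^{l-J}]$, define the *slacks*
$$S_l(u)=\big(|\mathbf x(\epsilon^{-l}u)|+1-R(l)\big)^+,\qquad X_{l,i}(u)=\big(x_i(\epsilon^{-l}u)-R(l-a_i)\big)^+ .$$
They are at most $n_0+1$, and $S_l$ is nondecreasing. The budget gives $S_J\le\sigma+\delta$. We abbreviate $z_i(u)=X_{a_i,i}(u)=x_i(\epsilon^{-a_i}u)$, and write $\mathrm{len}$ for Lebesgue measure.

**Step 1: The ladder is forced.**

**Claim 6.6.** *For each $l\in[J]$, we have $S_l(u)=\sum_iX_{l,i}(u)$ outside a set of negligible length.*

*Proof.* Let $M_l$ be the mass of the allocations that have $x_i<R(l-a_i)$ for some $i$. By (4), the identity holds for all other allocations, and $\mu(|\mathbf x|+1<R(l))\le M_l$. Only battlefields with $a_i<l$ contribute to $M_l$. For such an $i$, apply (7) with a single nonzero bid $y_i$ that increases to $R(l-a_i)$. This gives
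$$w_i\,\mu\big(x_i<R(l-a_i)\big)\le\Gamma'+M_{l-a_i}.$$
By induction, $\Gamma'+M_l\le(\Gamma'+\sum_i1/c_i)^l\,\epsilon^{1-l}$. The exceptional set has length at most $\epsilon^lM_l$, which is negligible. ∎

**Claim 6.7.** *Let $a_i<l\le J$, and let $U$ be uniform on $(0,t]$ with $t\le\epsilon^{l-J}$. Then $U$ can be coupled with a uniform variable $U'$ on $(0,c_it]$ so that*
$$\mathbb E\big(S_{l-a_i}(U')-X_{l,i}(U)\big)^+\le\frac{(n_0+1)\,\Gamma'\epsilon}{c_it}.$$

*Proof.* For $y\ge0$, apply (7) to the single bid $y_i=R(l-a_i)+y$ and multiply by $\epsilon^{l-a_i}$. We obtain
$$c_i\,\mathrm{len}\{X_{l,i}\le y\}\le\Gamma'\epsilon+\mathrm{len}\{S_{l-a_i}\le y\}.$$
Since $S_{l-a_i}$ is nondecreasing, it follows that
$$\Pr[X_{l,i}(U)\le y]\le\Pr[S_{l-a_i}(U')\le y]+\Gamma'\epsilon/(c_it).$$
Couple the two variables by their quantiles, and integrate over $y\in[0,n_0+1]$. ∎

**Step 2: The atoms are pinned.** For a base field $j$ of a group $g$, let
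$$G_j(y)=\frac{c_j}\delta\,\mathrm{len}\{u>1-p_g:\ z_j(u)\le y\}.$$

**Lemma 6.8.** *There is a positive $\Delta=O(\delta)$ such that, for every set $I$ of base fields and all nonnegative bids with $\sum_{j\in I}y_j\le1-\Delta$, we have $\sum_{j\in I}G_j(y_j)\le1+\Delta$.*

*Proof.* Let $\bar S_l(t)$ be the average of $S_l$ over $(0,t]$. When $t$ is the coefficient of a word of exponent $J-l$, Claims 6.6 and 6.7 give, up to a negligible error,
$$\bar S_l(t)\ge\sum_{i:\,a_i<l}\bar S_{l-a_i}(c_it).$$
Fix a battlefield $i$ that is not a dummy. Starting from $\bar S_J(1)\le\sigma+1$, apply this inequality along the word of Observation 6.4(iii). At a doubler, keep the two equal terms of both doublers. At any other letter, keep only the term of that letter. Up to a negligible error, we get $2^{L-1}\bar S_{a_i}(\kappa_i)\le\sigma+1$.

By the choice of $L$ and Claim 6.6, the average of $z_i$ over $(0,\kappa_i]$ is at most $\delta^4$. By Markov's inequality,
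$$\mathrm{len}\{u\le\kappa_i:\ z_i(u)\le\delta^2\}\ge(1-\delta^2)\kappa_i .$$

Now extend the given bids by zeros, and add $\delta^2$ to every light battlefield. For a suitable $\Delta=O(\delta)$ the total is at most $1$, so the right side of (7) equals $\Gamma'$. Since $w_i\,\mu(x_i\le y)=c_i\,\mathrm{len}\{z_i\le y\}$, we obtain
$$(1-\delta^2)\sum_ic_i\kappa_i+\delta\sum_{j\in I}G_j(y_j)\le\sum_ic_i\kappa_i+\delta+\delta^2 .$$
Each $c_i\kappa_i$ is zero or a product of two coefficients from the table, so $\sum_ic_i\kappa_i=O(1)$. Dividing by $\delta$ completes the proof. ∎

In particular, every jump field $j$ of $g$ satisfies
$$\mathrm{len}\{u>1-p_g:\ z_j(u)\le1-\Delta\}=O(\delta). \tag{8}$$

**Step 3: The readers form a pattern.** Define $F_g(u)$ by summing over the fine fields $j$ of $g$. For a source the summand is $\min\{z_j(u),\ell_j\}$, and for the idle group it is $\min\{z_j(u),1\}$. For the other groups $F_g=0$.

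Let $U$ be uniform on $(0,1]$. For each reader $i$ of each group $g$, Claim 6.7 with $l=J$ gives a uniform variable $U_i$ on $(0,c_i]$. We couple all of them to the same $U$. Say that $i$ is *on* if $U_i>1-p_g$. Put $Z_i=\tau_g+F_g(U_i)$ if $i$ is on, and $Z_i=0$ otherwise. Reader $e$ of $g$ is off with probability exactly $(1-p_g)^e$.

By Claim 6.6 and (8), $\mathbb E(Z_i-S_{l_g}(U_i))^+=O(\delta)$. By Claim 6.7, it follows that $\mathbb E(Z_i-X_{J,i}(U))^+=O(\delta)$. Claim 6.6 and the bound $S_J\le\sigma+\delta$ now give
$$\mathbb E\Big(\sum_iZ_i-\sigma\Big)^+=O(\delta). \tag{9}$$

Let $\Theta$ be the total tag of the readers that are on. We have $\sum_iZ_i\ge K\Theta$ and $\sigma=Kt_*+K-1$, and $\Theta$ is an integer. So (9) implies $\mathbb E(\Theta-t_*)^+=O(\delta)$. On the other hand, $\mathbb E\Theta=t_*$ by (B1). Hence $\Pr[\Theta\ne t_*]=O(\delta)$.

When $\Theta=t_*$, Observation 6.2 gives a pattern $\Pi$ with the correct counts. Each $\pi$ arises in this way with probability at most $q_\pi$. We can therefore define $\Pi$ on the remaining event so that its distribution is exactly $q$.

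Let $V'$ be the sum of $F_s(U_i)$ over the source readers that are on. Suppose $\Theta=t_*$. If $\Pi$ is not idle, then $\sum_iZ_i-\sigma=V'-b_\Pi$. If $\Pi$ is idle, with group $g$ and reader $i$, then $V'=0$ and the same difference equals $F_g(U_i)-T$. Thus (9) yields
$$\mathbb E(V'-b_\Pi)^+=O(\delta), \tag{10}$$
$$\frac1{p_g}\int_{1-p_g}^1F_g(u)\,du\le T+O(\delta)\qquad\text{for the idle group }g. \tag{11}$$

**Step 4: Calibration.** It remains to bound the means of the sources from below. By (11), the calibration fields are cheap for player 2 to attack. By Lemma 6.8, this leaves no room for other fields to be cheaper than intended.

**Lemma 6.9.** *Every fine field $j$ of a source has $G_j(y)\le y+O(\delta)$ for $0\le y\le1-O(\delta)$.*

*Proof.* Let $g$ be the idle group. For each of its fine fields $i$, define a variable $Y_i$. With probability $1/(1+2\Delta)$ it equals $\min\{z_i(u),1\}$ for $u$ uniform on $(1-p_g,1]$, and otherwise it equals $1$. Since $c_i=\delta\ell_i/p_g$, for $y<1$ we have
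$$G_i(y)\ge(1+2\Delta)\,\ell_i\Pr[Y_i\le y].$$

The *width* of a calibration pair $(i,i')$ is $\ell_i$, and its *price* is $\mathbb EY_i+\mathbb EY_{i'}$. Let $y_i$ be the $\theta$-quantile of $Y_i$, and let $y_{i'}$ be the $(1-\theta)$-quantile of $Y_{i'}$. Averaged over $\theta\in(0,1)$, their sum equals the price. Fix a $\theta$ for which the sum is at most the price. If the price is below $1$, these bids satisfy
$$G_i(y_i)+G_{i'}(y_{i'})\ge(1+2\Delta)\,\ell_i. \tag{12}$$
By Lemma 6.8, every family of pairs of total width $1$ therefore has total price more than $1-\Delta$.

Let $f_t$ be the average price of the pairs of width $2^{-t}$, and put $s_t=f_1+\dots+f_{t-1}+2f_t$. Averaging over the families with widths $2^{-1},\dots,2^{-(t-1)},2^{-t},2^{-t}$ gives $s_t\ge1-\Delta$. Moreover, $\sum_ts_t=\sum_t(T-t+2)f_t$ is the total price of all pairs, which is at most $T+O(\delta)$ by (11). Hence every $s_t$ equals $1+O(\delta)$. Since $s_1=2f_1$ and $s_{t+1}-s_t=2f_{t+1}-f_t$, we get $f_t=2^{-t}+O(\delta)$.

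Let $v\in[0,1)$ be a multiple of $\delta$. For each nonzero binary digit of $v$, take a cheapest pair of the corresponding width. These pairs have total width $v$ and total price at most $v+\Delta'$, for some positive $\Delta'=O(\delta)$. Given $y\le1-\Delta-\Delta'$, choose the largest such $v$ with $y+v+\Delta'\le1-\Delta$. Apply Lemma 6.8 to these pairs together with the bid $y$ on $j$. By (12), $G_j(y)\le1+\Delta-v=y+O(\delta)$. ∎

*Proof of Theorem 6.1(b).* Fix a source $s$ with rate $p$ and width $\ell$, and let $c$ be the largest coefficient of its readers. Let $D_s=4\ell-F_s=\sum_j(\ell-z_j)^+$, where $j$ ranges over its four fine fields. By Lemma 6.9,
$$\int_{1-p}^cD_s=\sum_j\int_0^\ell\mathrm{len}\{u\in(1-p,c]:z_j(u)\le y\}\,dy\le4\cdot\frac p\ell\cdot\frac{\ell^2}2+O(\delta)=2p\ell+O(\delta). \tag{13}$$
For $y$ within $O(\delta)$ of $1$, we used the trivial bound $c$ on the length.

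Let $\nu_s$ be the law of $F_s(u)$ for $u$ uniform on $(1-p,1]$. It is supported on $[0,4\ell]$, and by (13) its mean is at least $2\ell-O(\delta)$.

A reader $i$ of $s$ contributes
$$\frac1{c_i}\Big(4\ell\,(c_i-1+p)-\int_{1-p}^{c_i}D_s\Big)$$
to $\mathbb EV'$. If the integral were $2p\ell$, this would be the mean of the corresponding outlet in (B2). By (13), no reader falls short of that mean by more than $O(\delta)$. By (10) and (B2), no reader can then exceed it by more than $O(\delta)$. For the first reader, which has $c_i=1$, this says that $\int_{1-p}^1D_s\ge2p\ell-O(\delta)$. Together with (13), it gives $\int_1^cD_s=O(\delta)$.

Now define the outlet that corresponds to reader $i$. It is off if $U_i\le1-p$, it has value $F_s(U_i)$ if $1-p<U_i\le1$, and it has value $4$ if $U_i>1$. The last case occurs only when $\ell=1$. These outlets have exactly the distributions of Definition 5.1, and their total value $V$ satisfies $\mathbb E|V-V'|=O(\delta)$. By Step 3 and (10), they form an $O(\delta)$-coupling with $\Pi$. By the choice of $T$, it is an $\eta$-coupling. ∎

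The number of battlefields and the number $J$ are polynomial. The coefficients and $\epsilon$ have polynomially many bits. So the instance is computed in polynomial time, and Theorem 6.1 is proved.

## 7 Discrete Colonel Blotto

The two parts of Theorem 6.1 use slightly different budget ratios. We spend this margin on rounding and on ties.

*Proof of Theorem 3.1.* Apply Lemma 5.4 and then Theorem 6.1. Let $k$ be the number of battlefields, and put
$$r_0=\frac{n_0}{n_0+1}<r_1=\frac{n_0+\delta}{n_0+\delta+1},\qquad m=\Big\lceil\frac{2k+1}{r_1-r_0}\Big\rceil,\qquad n=\lceil r_0m\rceil+k .$$
These numbers have polynomially many bits, and $n\le r_1m-k\le r_1(m-k)$. Allocations now include the heavy battlefield again.

**Yes-instances.** Scale the strategy of Theorem 6.1(a) to the budgets $r_0m$ and $m$. Replace each bid $x_i$ by $\lfloor x_i\rfloor+1$. This uses at most $n$ troops and turns every win or tie into a strict win. The new strategy guarantees $u_1$ with payoff $\mathsf u^-$ against every real allocation.

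**No-instances.** Consider the discrete game $\mathcal B(n,m-k,\mathbf w)$ with payoff $\mathsf u^-$. We claim that its value is below $u_0$. Otherwise some strategy guarantees $u_0$ against integer allocations. It also does so against real allocations, since rounding $\mathbf y$ down does not change $\mathsf u^-(\mathbf x,\mathbf y)$ when $\mathbf x$ is integral. As $n/(m-k)\le r_1$, scaling this strategy and applying Theorem 6.1(b) gives an $\eta$-coupling. This contradicts Lemma 5.4.

By the minimax theorem, player 2 has a distribution over integer allocations $\mathbf y$ of $m-k$ troops that holds every integer allocation below $u_0$. Let him add one troop to every battlefield. For a real bid, $x_i\ge y_i+1$ implies $\lfloor x_i\rfloor>y_i$. Hence $\mathbb E\,\mathsf u^+<u_0$ against every real allocation of player 1.

Finally, multiply the weights, $u_0$ and $u_1$ by a common denominator, and let $u$ be the resulting value of $u_0$. ∎

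## 8 Further Complexity Results

In the following statements, ties may be won, lost, or split equally.

**Corollary 8.1.** *Deciding whether the value of a discrete Colonel Blotto game is at least a given number is EXP-complete. In both the discrete and the continuous game with integer weights, approximating the value within $1/3$ is EXP-hard.*

*Proof.* Hardness follows from Theorem 3.1. The discrete game has a payoff matrix of exponential size, so linear programming solves it in exponential time. ∎

Relative to the total weight, the error $1/3$ is singly exponentially small. For the continuous game with equal splitting, the approximation scheme of [6] reaches such accuracy in exponential time.

**Corollary 8.2.** *There is a constant $c>0$ such that no deterministic algorithm solves any of the problems in Corollary 8.1 in time $O(2^{N^c})$ on inputs of length $N$. In particular, none approximates the value within $\epsilon$ in time polynomial in $N$ and $\log(1/\epsilon)$.*

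*Proof.* By the time hierarchy theorem, some language in EXP cannot be decided in time $O(2^s)$ on strings of length $s$. Its reduction produces instances of length $O(s^a)$ for some constant $a$. Any $c<1/a$ works. ∎

Thus the polynomial dependence on the number of troops in [1, 4] cannot be made polylogarithmic. The same holds for the dependence on $1/\epsilon$ when the value is estimated by methods such as those of [2, 6]. Our last result concerns the strategies themselves.

**Corollary 8.3.** *For the discrete game with integer weights, each of the following implies EXP = PSPACE.*

*(a) For some choice of a maximin strategy of player 1 in each instance, the probability of a given allocation can be computed to $b$ bits in space polynomial in $b$ and the input length.*

*(b) Every instance has a circuit of polynomial size that maps random bits to allocations of player 1 and guarantees at least the value minus $1/2$.*

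*Proof.* We decide the instances of Theorem 3.1 in polynomial space. Under (a), enumerate the allocations of player 2, and for each of them sum over the allocations of player 1. Polynomially many bits of each probability determine the value within $1/3$.

Under (b), enumerate all circuits of the given size that output only feasible allocations. Compute the guarantee of each by enumerating its random bits and the responses of player 2. Accept if some circuit guarantees at least $u+1/2$. ∎

Our instances have many battlefields and weights of very different magnitudes. We leave open the complexity of the game with a fixed number of battlefields, and with weights in unary and troops in binary.
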